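\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Log}{\operatorname{Log}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\textbf{Explicit formula for the Benjamin--Ono equation with step-like initial data and applications to the Gurevich--Pitaevskii problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
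\begin{document}
\maketitle

\begin{abstract}
We determine the long time behavior of the Benjamin--Ono equation for every real initial datum whose derivative is a Schwartz function, with arbitrary limits at $\pm\infty$. Uniformly on the line, the solution splits into finitely many solitons and either a rarefaction wave or an undular bore, as predicted by modulation theory. We also compute the phase of the oscillations inside the bore, which contains a logarithm of time. The proof rests on a version of G\'erard's explicit formula which remains valid for these nondecaying data.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The Benjamin--Ono equation}
Long internal waves in a deep stratified fluid are modelled by the Benjamin--Ono equation \cite{Ben,Ono},
\begin{equation}\label{BO}
\partial_tu=\partial_x(|D|u-u^2),\qquad u(0,x)=u_0(x),\qquad (t,x)\in\R\times\R .
\end{equation}
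Here $D=-i\partial_x$, and $|D|u$ is the Hilbert transform of $\partial_xu$. We consider data with different limits at the two ends of the line. Since $c+u(t,x-2ct)$ is again a solution, one of the limits can be taken to be zero. Our standing assumption is
\begin{equation}\label{data}
u_0\ \text{is real valued},\qquad u_0'\in\mathcal S(\R),\qquad u_0(-\infty)=a,\qquad u_0(+\infty)=0 .
\end{equation}
The Cauchy problem for such data was solved by Iorio, Linares and Scialom.

\begin{theorem}[\cite{ILS}]\label{wp}
Under \eqref{data}, equation \eqref{BO} has a unique solution such that $u-u_0\in C(\R,H^s(\R))$ for every $s$.
\end{theorem}

To describe this solution as $t\to\infty$ is the Gurevich--Pitaevskii problem, first posed for the Korteweg--de Vries equation in \cite{GP}. It is the basic problem in the theory of dispersive shock waves. Our purpose is to solve it for \eqref{BO}, with no smallness, monotonicity or spectral assumption.

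\subsection{The Lax pair}
We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\langle f,g\rangle=\int f\bar g\,dx$ and $c_+=\max(c,0)$. The space $L^2_\pm$ consists of the $L^2$ functions with Fourier support in $\pm\xi\ge0$, and $\Pi$ is the orthogonal projector onto $L^2_+$. Elements of $L^2_+$ are identified with their holomorphic extensions to the upper half-plane $\C_+$. For $b$ real and bounded, we set $T_bf=\Pi(bf)$. The Lax operator $L_b=D-T_b$ is self-adjoint on $L^2_+$, with domain $H^1_+=H^1\cap L^2_+$.

The operator $G$ is defined by $\widehat{Gf}=i\partial_\xi\hat f$ for $f\in L^2_+$ with $\hat f\in H^1(0,\infty)$. With $I_+(f)=\hat f(0^+)$, we have
\begin{equation}\label{G}
Gf=xf+\frac{I_+(f)}{2i\pi},\qquad (G-z)^{-1}f=\frac{f-f(z)}{x-z}\quad(z\in\C_+).
\end{equation}

The solitons of \eqref{BO} are the functions $R_\beta(x-2\beta t)$, where
\[
R_\beta(x)=\frac{4\beta}{1+4\beta^2x^2},\qquad\beta>0 .
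\]
The only negative eigenvalue of $L_{R_\beta}$ is $-\beta$, and it is simple \cite{Sun}. If $b$ is bounded and $\langle x\rangle b\in L^2$, the negative spectrum of $L_b$ consists of finitely many simple eigenvalues \cite{Wu}. Since $L_{u_0}+a_+\ge L_{(u_0-a_+)_+}$, the spectrum of $L_{u_0}$ below $-a_+$ consists of finitely many eigenvalues. We denote them, with multiplicity, by
\[
-\beta_1\le\dots\le-\beta_N<-a_+\qquad(N\ge0).
\]

\subsection{The explicit formula}
For $u_0$ real and bounded, let $A_t=G-2tL_{u_0}$, with domain $\{f\in L^2_+:e^{it\xi^2}\hat f\in H^1(0,\infty)\}$. Then $-iA_t$ is maximally dissipative, and we can define
\begin{equation}\label{Omega}
\Omega_tf(z)=\frac1{2i\pi}I_+\big((A_t-z)^{-1}f\big),\qquad f\in L^2_+,\quad z\in\C_+ .
\end{equation}
For real $u_0\in H^2(\R)$, G\'erard \cite{Ger} proved (see also the proof of \cite[Lemma 3.1]{Chen}) that
\begin{equation}\label{Gerard}
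\Pi u(t)=\Omega_t\Pi u_0,\qquad \Omega_t=U(t)e^{itL_{u_0}^2},\qquad L_{u(t)}=U(t)L_{u_0}U(t)^*,
\end{equation}
where $U'=i(T_{|D|u}-T_u^2)U$ and $U(0)=\mathrm{Id}$. Chen \cite{Chen} extended the first identity to $u_0\in L^2(\R)$. When $a\ne0$, the vector $\Pi u_0$ is not available. We use instead the kernels
\[
e_z(x)=\frac{i}{\sqrt{2\pi}\,(x-\bar z)},\qquad \langle f,e_z\rangle=\sqrt{2\pi}f(z),\qquad Ge_z=\bar ze_z .
\]

\begin{theorem}\label{formula}
Assume \eqref{data}. For every $t$, the operator $\Omega_t$ is unitary on $L^2_+$, and
\[
\Omega_tA_t=G\,\Omega_t,\qquad \Omega_tL_{u_0}=L_{u(t)}\Omega_t .
\]
For $z\in\C_+$, the vector $\varphi_z=\Omega_t^*e_z$ is the unique solution of $A_t\varphi_z=\bar z\varphi_z$ with $I_+(\varphi_z)=\sqrt{2\pi}$. The Poisson extension of $u(t)$ is given by
\begin{equation}\label{Berezin}
P[u(t)](z)=\frac1{2\Im z}-2\Im z\,\langle L_{u_0}\varphi_z,\varphi_z\rangle .
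\end{equation}
\end{theorem}

\subsection{Long time asymptotics}
Assume first that $a>0$. For $0<\beta<a$, we set
\begin{equation}\label{param}
k=a-\beta,\qquad\sigma=\frac1{2\pi}\log\frac k\beta,\qquad\nu=-\frac12+i\sigma,
\end{equation}
and we introduce Benjamin's periodic wave
\[
Q_\beta(x)=\frac{k^2}{a+\beta-2\sqrt{a\beta}\cos kx}.
\]
It converges locally uniformly to $a$ as $\beta\to0$, and to $R_a$ as $\beta\to a$. We therefore put $Q_\beta=a$ for $\beta\le0$ and $Q_\beta=R_a$ for $\beta\ge a$.

The phase of the bore involves one scattering coefficient. Fix $\chi$ with $\chi'\in\mathcal S(\R)$, $\chi(-\infty)=1$ and $\chi(+\infty)=0$. Let $X_\beta$ be the space of functions
\begin{equation}\label{X}
m=\alpha\chi(x)e^{ikx}+S(x+i)^\nu+m_1,\qquad\alpha,S\in\C,\quad\langle x\rangle^{3/4}m_1\in H^1(\R),
\end{equation}
with Fourier support in $[0,\infty)$. Its norm is $|\alpha|+|S|+\|\langle x\rangle^{3/4}m_1\|_{H^1}$. The numbers $\alpha,S$ do not depend on $\chi$. All powers are principal powers. The equation $L_{u_0}m=-\beta m$ is understood as follows:
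\begin{equation}\label{Jost}
(D+\beta-u_0)m\ \text{ has Fourier support in }(-\infty,0].
\end{equation}

\begin{proposition}\label{scat}
For $0<\beta<a$, equation \eqref{Jost} has exactly one solution in $X_\beta$ with $\alpha=1$. Its coefficient $S=S(\beta)$ satisfies $2\pi\beta|S(\beta)|^2=1$.
\end{proposition}

\begin{theorem}[Undular bore]\label{bore}
Assume \eqref{data} with $a>0$. There are functions $x_j(t)=2\beta_jt+o(t)$ such that
\[
v(t,x)=u(t,x)-\sum_{j=1}^NR_{\beta_j}(x-x_j(t))
\]
has the following properties as $t\to+\infty$.

\noindent{\rm(i)} For every $\ell>0$,
\[
\sup_{x_*\in\R}\ \inf_{y\in\R}\ \sup_{|x-x_*|\le\ell}\big|v(t,x)-Q_{x_*/2t}(x-y)\big|\longrightarrow0 .
\]
Moreover, $v\to0$ uniformly for $x\ge(2a+\delta)t$, for every $\delta>0$.

\noindent{\rm(ii)} For every $\delta>0$, uniformly for $0<x\le(2a-\delta)t$,
\begin{equation}\label{asym}
u(t,x)=\frac{k^2}{a+\beta-2\sqrt{a\beta}\cos\Theta(t,x)}+o(1),
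\end{equation}
where $\beta=x/2t$, the numbers $k,\sigma$ are given by \eqref{param}, and
\begin{equation}\label{phase}
\Theta=tk^2+\sigma\log(2tk)-\frac1{2\pi}\int_0^{k/\beta}\frac{\log\tau}{1+\tau}\,d\tau-\frac{7\pi}6+\arg S(\beta).
\end{equation}
\end{theorem}

\begin{theorem}[Rarefaction wave]\label{fan}
Assume \eqref{data} with $a\le0$. There are functions $x_j(t)=2\beta_jt+o(t)$ such that, as $t\to+\infty$,
\[
\sup_{x\in\R}\Big|u(t,x)-\max\Big(a,\min\Big(\frac x{2t},0\Big)\Big)-\sum_{j=1}^NR_{\beta_j}(x-x_j(t))\Big|\longrightarrow0 .
\]
\end{theorem}

\begin{remark}
Part {\rm(i)} of Theorem \ref{bore} includes the two edges of the bore. It shows that $u\to a$ uniformly on $x\le0$, that the front of the bore is a train of separating copies of $R_a$, and that $\sup_xv(t,x)\to4a$. Negative times are covered by the symmetry $u(-t,-x)$.
\end{remark}

\begin{remark}
The profile $Q_{x/2t}$ was derived formally by Matsuno \cite{Mat} and by Jorge, Minzoni and Smyth \cite{JMS} from the Whitham equations of \cite{DK}. These equations give only the term $tk^2$ of the phase. For the Korteweg--de Vries equation, rigorous results come from inverse scattering, see Khruslov \cite{Khr} and Egorova, Gladka, Kotlyarov and Teschl \cite{EGKT}. We know of no earlier rigorous description for \eqref{BO} with $a\neq0$.

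The closest results concern decaying data. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution, which contains the case $a=0$ of Theorem \ref{fan}. Badreddine, Killip and Vi\c san \cite{BKV} found the limits along rays for all $L^2$ data. The use of $\Omega_t$ on vectors other than $\Pi u_0$ comes from \cite{Chen,GGM}.
\end{remark}

\begin{remark}
The logarithm in \eqref{phase} is a nonlocal effect. The Lax operator has no waves moving to the left, and at energy $-\beta$ it has no waves on the right of the step. The incoming wave $e^{ikx}$ is therefore neither reflected nor transmitted. It is converted into the tail $(x+i)^\nu$, whose phase turns by $\sigma\log t$ between the scales $1$ and $t$.
\end{remark}

\subsection{Zero dispersion limit}
The function $u^\e(t,x)=u(t/\e,x/\e)$ solves $\partial_tu^\e=\partial_x(\e|D|u^\e-(u^\e)^2)$. Its initial datum $u_0(x/\e)$ tends to the step $a\one_{x<0}$. Thus the above theorems also give strong small dispersion asymptotics for the Riemann problem. Since the mean value of $Q_\beta$ is $a-\beta$, we obtain in particular the following weak limit.

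\begin{corollary}
For $a>0$ and $t>0$, as $\e\to0$, the function $u^\e(t)$ converges weakly-$*$ in $L^\infty(\R)$ to $a\one_{x<0}+(a-\frac x{2t})\one_{0<x<2at}$.
\end{corollary}

\begin{remark}
Inside the bore, this is the alternating sum of the three branches $a$, $x/2t$, $0$ of the multivalued Burgers solution. It agrees with the formula known for decaying data \cite{MX,GerZD,Chen}. Strong asymptotics for rational decaying data were obtained by Blackstone, Gassot, G\'erard and Miller \cite{BGGM}.
\end{remark}

\subsection{Structure of the paper}
In Section \ref{s2}, we prove Theorem \ref{formula} and deduce bounds on $u$ which are uniform in time.

In Section \ref{s3}, we classify all limits of translates of $u(t)$. This gives Theorem \ref{bore}(i) and Theorem \ref{fan}.

In Section \ref{s4}, we compute the phase by testing the equation for $\varphi_z$ against a suitable function. This gives Proposition \ref{scat} and Theorem \ref{bore}(ii).

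Section \ref{s5} lists open problems. The Appendix treats the Wiener--Hopf problem used in Section \ref{s4}.

\section{Proof of the explicit formula and of the uniform bounds}\label{s2}

\begin{proof}[Proof of Theorem \ref{formula}]
Let $\psi\in C_c^\infty(\R;[0,1])$ be equal to $1$ near $0$, and let $\psi_R=\psi(\cdot/R)$ for $R\geq1$. Let $u^R$ be the solution with datum $u_0^R=\psi_Ru_0$. The function $\psi_Ru$ satisfies \eqref{BO} up to the error
\[
\psi_R|D|u_x-|D|(\psi_Ru_x+\psi_R'u)+2(\psi_R^2-\psi_R)uu_x+2\psi_R\psi_R'u^2 .
\]
This error tends to $0$ in $H^2$ as $R\to\infty$, locally uniformly in time. On a bounded time interval, the usual energy estimate for $d=u^R-\psi_Ru$ gives
\[
\Big|\frac d{dt}\|d\|_{H^2}\Big|\le C(1+\|d\|_{H^2})\|d\|_{H^2}+o(1),\qquad d(0)=0 .
\]
Hence $d\to0$ in $H^2$.

It follows that $T_{u^R(t)}\to T_{u(t)}$ and $T_{|D|u^R(t)}\to T_{|D|u(t)}$ strongly, with locally uniform bounds. Consequently $U^R(t)\exp(itL^2_{u_0^R})$ converges strongly to the unitary operator $U(t)\exp(itL_{u_0}^2)$, and this operator intertwines $L_{u_0}$ and $L_{u(t)}$. By the resolvent identity, $(A_t^R-z)^{-1}f\to(A_t-z)^{-1}f$ in the graph norm of $G-2tD$. As $I_+$ is continuous for this norm, the limit operator is $\Omega_t$.

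The resolvent identity and \eqref{G} give $(G-z)^{-1}\Omega_t=\Omega_t(A_t-z)^{-1}$. For $f\in\Dom A_t$, definition \eqref{Omega} gives
\begin{equation}\label{test}
\frac1{\sqrt{2\pi}}\langle(A_t-z)f,\varphi_z\rangle=\big(\Omega_t(A_t-z)f\big)(z)=\frac{I_+(f)}{2i\pi}.
\end{equation}
Comparing with \eqref{G}, we get $I_+(\Omega_tf)=I_+(f)$. Since $\ker(G-\bar z)=\C e_z$, this proves the characterization of $\varphi_z$.

Finally, let $w$ be real and bounded, let $z,z'\in\C_+$, and put $\omega=z-\bar z'$. A direct computation gives
\begin{equation}\label{kernels}
\langle e_{z'},e_z\rangle=\frac i\omega,\qquad\langle L_we_{z'},e_z\rangle=\Big(\frac i\omega\Big)^2-\frac i\omega W(z,z'),
\end{equation}
where
\begin{equation}\label{W}
W(z,z')=\frac1{2i\pi}\int_\R w(x)\Big(\frac1{x-z}-\frac1{x-\bar z'}\Big)dx .
\end{equation}
Since $W(z,z)=P[w](z)$, the choice $w=u(t)$, $z'=z$ yields \eqref{Berezin}.
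\end{proof}

From now on $t\ge1$, and we write $A,\Omega$ for $A_t,\Omega_t$. Constants may depend on $u_0$. Put $M=1+\|u(t)\|_{L^\infty}$. The identity $D\Omega f=\Omega L_{u_0}f+T_{u(t)}\Omega f$ gives
\begin{equation}\label{H1}
\|\Omega f\|_{H^1}\lesssim M\|f\|_{H^1},\qquad\|\Omega f\|_{L^\infty}\lesssim M^{1/2}\|f\|_{H^1}.
\end{equation}
We shall also use the following consequence of \eqref{G}. If $f\in H^1_+$, $xf\in\C+L^2$, $x_*\in\R$ and $g\in L^2$, then $f\in\Dom A$, and
\begin{equation}\label{rule}
(x-x_*+2tu_0-2tD)f-g\in\C+L^2_-\quad\Longrightarrow\quad(A-x_*)f=\Pi g .
\end{equation}
Our next goal is to bound $M$. We begin with the region $|x|\gg t$.

\begin{lemma}\label{far}
There is $C_0$ such that $|u(t,x_*)-u_0(\pm\infty)|\lesssim M^{1/2}\,t/|x_*|$ whenever $\pm x_*\ge C_0t$.
\end{lemma}

\begin{proof}
The proof above did not use which limit of $u_0$ vanishes. After a Galilean transformation, we may thus assume that $u_0$ tends to $0$ on the side of $x_*$. We work with $u^R$ and the corresponding operators, and all estimates are uniform in $R$.

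With a smooth cutoff at scale $|x_*|$, write $u_0^R=v_1+v_2$, where $v_1=0$ for $|x-x_*|\le|x_*|/4$ and $v_2=0$ for $|x-x_*|\ge|x_*|/2$. Then $\|v_2\|_{H^1}\lesssim|x_*|^{-1}$. Put
\[
\rho=1+\frac{2tv_1}{x-x_*},\qquad F=e^{-\Pi\log\rho},\qquad f=\frac{1-F}{2t}.
\]
For $C_0$ large, we have $|\rho-1|\le1/2$, $\log\rho\in C_c^\infty$ and $\|\rho'\|_{H^1}\lesssim t/|x_*|$. Since $|F|=\rho^{-1/2}$, we also have $\|F'\|_{H^1}\lesssim t/|x_*|$. Next,
\[
(x-x_*+2tu_0^R-2tD)f=u_0^R+DF-v_2F+\frac{(x-x_*)(1-\rho F)}{2t}.
\]
The last term lies in $\C+L^2_-$, because $\rho F=e^{(1-\Pi)\log\rho}$. By \eqref{rule}, $\Pi u_0^R=(A^R-x_*)f+r$ with $\|r\|_{H^1}\lesssim t/|x_*|$. We apply $\Omega^R$ and evaluate at $x_*$. From \eqref{G} and \eqref{Gerard},
\[
\Pi u^R(t,x_*)=\frac{I_+(f)}{2i\pi}+\Omega^Rr(x_*)=\frac1{4i\pi t}\int_\R\log\rho\,dx+\Omega^Rr(x_*).
\]
The first term is the zero dispersion formula of \cite{GerZD,Chen}, and here it is purely imaginary. It remains to take real parts, use \eqref{H1}, and let $R\to\infty$.
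\end{proof}

\begin{lemma}\label{tail}
Let $C>0$ and $z\in\C_+$. For $t$ large and $|x_*|\le2Ct$, we have $\|\varphi_{x_*+z}\|_{H^2}\lesssim_{C,z}1$.
\end{lemma}

\begin{proof}
Put $\e=1/2t$, $\beta=\e x_*$ and $\varphi=\varphi_{x_*+z}$. By Theorem \ref{formula}, $\varphi\in\Dom L_{u_0}^2\subset H^2$ and $\|\varphi\|_{L^2}^2=1/(2\Im z)$. For $\xi>0$,
\[
(i\e\partial_\xi-\xi-\beta-\e\bar z)\hat\varphi=-\widehat{u_0\varphi}.
\]
Let $\psi$ be smooth, with $\psi(s)=1$ for $s\le1/2$ and $\psi(s)=0$ for $s\ge1$. Let $\theta$ be smooth, with $\theta(\xi)=0$ for $\xi\le C+2$ and $\theta(\xi)=1$ for $\xi\ge C+3$. For $j=1,2$, define
\[
r_j(\xi)=\int_\R e^{-ix\xi}\frac{\theta(\xi)\psi(\e x)}{(\xi+\beta-\e x)^j}\,u_0(x)\varphi(x)\,dx .
\]
The fraction is a symbol of order $-j$, uniformly in $\e$ and $\beta$. Hence $\|\langle\xi\rangle^lr_j\|_{L^2}\lesssim\|\varphi\|_{H^{l-1}}$ for $l=1,2$.

Let $g=(1-\psi(\e x))u_0\varphi$. The decay of $u_0$ gives $\|g\|_{H^l}\lesssim\e^2\|\varphi\|_{H^l}$. For $\xi\ge C+3$, the function $d=\hat\varphi-r_1$ satisfies
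\[
(i\e\partial_\xi-\xi-\beta-\e\bar z)d=-\hat g+\e\bar zr_1+i\e r_2 .
\]
Thus $\partial_\xi|d|\le-\Im z\,|d|+\e^{-1}|\hat g|+|zr_1|+|r_2|$. We integrate this inequality from a point of $[C+3,C+4]$ at which $|d|\lesssim1$. Young's inequality yields
\[
\|\varphi\|_{H^l}\lesssim1+\|\varphi\|_{H^{l-1}}+\e\|\varphi\|_{H^l},\qquad l=1,2,
\]
and the lemma follows for $\e$ small.
\end{proof}

\begin{corollary}\label{bounds}
We have $\sup_{t\ge0}\|u(t)\|_{L^\infty}<\infty$. For every $C>0$, the norm $\|u(t)\|_{H^1(x_*-1,x_*+1)}$ is bounded uniformly for $t\ge0$ and $|x_*|\le2Ct$.
\end{corollary}

\begin{proof}
By Theorem \ref{wp}, we may take $t$ large. Let $|x_*|\le2Ct$ and $z=x_*+i$. Lemma \ref{tail} and \eqref{Berezin} give $|P[u(t)](z)|\lesssim1$. By Lemma \ref{tail} and \eqref{H1}, the function
\[
h=\Pi(u(t)e_z)=De_z-\Omega L_{u_0}\varphi_z
\]
satisfies $\|h\|_{L^\infty}\lesssim M^{1/2}$ and $\|h\|_{H^1}\lesssim M$.

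Take $w=u(t)$ in \eqref{W}. Then $h=W(\cdot,z)e_z$ on $\C_+$, and $2\Re W(z',z)=W(z',z')+W(z,z)$. Therefore, on the real line,
\[
u(t)=2\Re(h/e_z)-P[u(t)](z).
\]
Together with Lemma \ref{far}, this gives $M\lesssim M^{1/2}$, so $M\lesssim1$. The same identity then gives the $H^1$ bound.
\end{proof}

\section{Proof of the uniform asymptotics}\label{s3}

Let $t_n\to+\infty$ and $x_n/2t_n\to\beta\in\R$. By Corollary \ref{bounds}, a subsequence of $u(t_n,x_n+\cdot)$ converges boundedly and locally uniformly to some function $w$. The main step is to identify $w$.

\begin{proposition}\label{profiles}
{\rm(a)} If $\beta\le0$, then $w$ is the constant $\max(a,\beta)$.

\noindent{\rm(b)} If $0<\beta<a$, then $w$ is a translate of $Q_\beta$.

\noindent{\rm(c)} If $\beta>0$ and $\beta\ge a$, then $w$ is zero or a translate of $R_\beta$.
\end{proposition}

We pass freely to subsequences. Put
\[
\e=\frac1{2t_n},\qquad s=\e x,\qquad\beta^{(n)}=\e x_n,\qquad k_n=a-\beta^{(n)},\qquad k=(a-\beta)_+ .
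\]
We rescale the eigenvector by setting $\Phi_z(s)=\e^{-1/2}\varphi_{x_n+z}(s/\e)$. Its equation becomes
\begin{equation}\label{scaled}
(s-\beta^{(n)}-\e\bar z-\e D_s)\Phi_z+\Pi\big(u_0(s/\e)\Phi_z\big)=i\sqrt{\e/2\pi}.
\end{equation}
By Lemma \ref{tail}, $\e D_s\Phi_z$ is bounded in $L^2$. Hence $s\Phi_z-i\sqrt{\e/2\pi}$ is bounded in $L^2$, and
\begin{equation}\label{tight}
\|\Phi_z\|_{L^2(|s|>R)}\lesssim R^{-1/2},\qquad R\ge1 .
\end{equation}
Away from the step, $\Phi_z$ consists of at most two explicit waves.

\begin{lemma}\label{waves}
There are holomorphic functions $p,q$ on $\C_+$, with $p=0$ if $k=0$, such that for every $z\in\C_+$,
\[
\Phi_z=\overline{p(z)}\,e^{\frac{i(s+k_n)^2}{2\e}-i\bar z(s+k)}\one_{-k<s<0}+\overline{q(z)}\,e^{\frac{i(s-\beta^{(n)})^2}{2\e}-i\bar z(s-\beta_+)}\one_{s>\beta_+}+o(1)
\]
in $L^2_{\rm loc}(\R\setminus\{0\})$.
\end{lemma}

\begin{proof}
Let $\Phi\in L^2_+$ be a weak limit of $\Phi_z$. Passing to the limit in \eqref{scaled}, we see that $(s-\beta+a\one_{s<0})\Phi\in L^2_-$. Then $(s-\beta+a\one_{s<0})|\Phi|^2$ is a real integrable function with Fourier support in $(-\infty,0]$, so it vanishes. Thus $\Phi_z\rightharpoonup0$.

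Let $\delta>0$, and let $J$ be a compact interval in $\{\pm s>2\delta\}$. Put $u_\pm=u_0(\pm\infty)$ and $s_n=\beta^{(n)}-u_\pm$. Equation \eqref{scaled} gives, in $L^2(J)$,
\[
(s-s_n-\e\bar z-\e D_s)\Phi_z=h+O(\e^2),
\]
where
\[
h=i\sqrt{\e/2\pi}-\Pi\big(\one_{\pm s<\delta}\,(u_0(s/\e)-u_\pm)\Phi_z\big).
\]
On $J$, the last term is a nonsingular Cauchy integral of a weakly null sequence. Hence $h\to0$ in $C^\infty(J)$.

Suppose first that $s_\infty=\lim s_n$ satisfies $\pm s_\infty>0$. We choose $J$ with $s_\infty$ in its interior, and write $h=h(s_n)+(s-s_n)h_1$. Then $h_1\to0$ in $C^1(J)$, and $\Phi_z-h_1$ solves the same equation with right hand side $h(s_n)+o(\e)$. With $\mathcal E=\exp(i(s-s_n)^2/2\e-i\bar z(s-s_n))$, variation of constants gives
\[
\Phi_z=\mathcal E\Big(c_n-\frac{ih(s_n)}{\sqrt\e}\,\mathcal F_n(s)\Big)+o(1),\qquad\mathcal F_n(s)=\frac1{\sqrt\e}\int_{s_n}^s\frac{ds'}{\mathcal E(s')} .
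\]
The Fresnel integral $\mathcal F_n$ is uniformly bounded on $J$, and tends to $\sqrt{\pi/2}\,e^{-i\pi/4}\operatorname{sgn}(s-s_\infty)$ for $s\neq s_\infty$. As $\Phi_z$ is bounded in $L^2$, both $c_n$ and $h(s_n)/\sqrt\e$ are bounded. So, up to $o(1)$ in $L^2(J)$, the quotient $\Phi_z/\mathcal E$ is constant on each side of $s_\infty$.

If $\pm s_\infty\le0$, we take $h_1=h/(s-s_n)$ and reach the same conclusion without the Fresnel term.

For a test function $\psi$ supported in $\{s<s_\infty\}$, nonstationary phase gives $\Pi(\psi\mathcal E)\to0$ in $L^2$. Since $\Phi_z\in L^2_+$, the constant on the left of $s_\infty$ tends to $0$. The remaining constants are locally bounded antiholomorphic functions of $z$, up to $o(1)$, as one sees by pairing with a fixed test function times $e^{i(s-s_n)^2/2\e}$. Montel's theorem completes the proof.
\end{proof}

To measure the wave on the left, we define, for $\theta\in C_c^\infty([0,\infty))$,
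\[
\cc[\theta](x)=\int_0^\infty\theta(\xi)\,e^{i\xi(x+2t_nk_n)-it_n\xi^2}\,d\xi\in L^2_+ .
\]
Here and below, $D$ without a subscript is the derivative in $x$. An integration by parts gives
\begin{equation}\label{chirp}
(s+k_n-D)\cc[\theta]=i\e\theta(0)+i\e\,\cc[\theta'] .
\end{equation}
By the large time asymptotics of the free Schr\"odinger group,
\[
\cc[\theta]=\sqrt{2\pi\e}\,e^{-i\pi/4}e^{i(s+k_n)^2/2\e}\,(\theta\one_{[0,\infty)})(s+k_n)+o(1)\quad\text{in }L^2(dx).
\]
Lemma \ref{waves} therefore implies
\begin{equation}\label{pair}
\langle\one_{x<0}\,\cc[\theta],\varphi_{x_n+z}\rangle\longrightarrow\sqrt{2\pi}\,e^{-i\pi/4}\,p(z)\int_0^k\theta(\xi)e^{iz\xi}\,d\xi .
\end{equation}

\begin{lemma}\label{nonzero}
If $k>0$, then $p$ is not identically zero.
\end{lemma}

\begin{proof}
Take $0\ne\theta\in C_c^\infty((0,k))$ and $f_n=\cc[\theta]$. By nonstationary phase and the decay of $u_0-a$ at $-\infty$, we have $\|(u_0-a)f_n\|_{L^2}=O(\e^\infty)$. So $(A-x_n)f_n$ is bounded in $L^2$, by \eqref{chirp}. Also $f_n$ is bounded in $H^1$.

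By Theorem \ref{formula} and \eqref{H1}, the functions $g_n=(\Omega f_n)(x_n+\cdot)$ are bounded in $H^1_+\cap\Dom G$. This space is compactly embedded in $L^2$, and $\|g_n\|_{L^2}$ is a positive constant. If $p$ were zero, \eqref{pair} would give $g_n(z)\to0$ for all $z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profiles}]
Write $[f]$ for the kernel $f(z)\overline{f(z')}$, and put $E(z)=e^{ikz}$. The mass of $\Phi_z$ which concentrates at the step is described by
\[
K(z,z')=\lim_{\delta\to0}\lim_{n\to\infty}\int_{|s|<\delta}\Phi_{z'}\overline{\Phi_z}\,ds .
\]
We know that $\langle\Phi_{z'},\Phi_z\rangle=i/\omega$. By \eqref{tight} and Lemma \ref{waves}, the limit $K$ exists, and $\frac i\omega=\frac i\omega([p]-[pE]+[q])+K$. Equivalently,
\begin{equation}\label{m0}
1+[pE]=[p]+[q]-i\omega K .
\end{equation}
Both $K$ and $i/\omega-K$ are positive semidefinite kernels. Hence $K=\sum_l[\kappa_l]$ with $\kappa_l\in L^2_+$.

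By \eqref{scaled}, the rescaled function $L_{u_0}\varphi_{x_n+z'}$ equals $(s-\beta)\Phi_{z'}+o(1)$ in $L^2_{\rm loc}$. It is bounded in $L^2$ by Lemma \ref{tail}. Using \eqref{tight}, Lemma \ref{waves} and \eqref{m0}, we obtain
\begin{align*}
\lim_n\langle L_{u_0}\varphi_{x_n+z'},\varphi_{x_n+z}\rangle
&=-\frac{i\beta}\omega+[p]\int_{-k}^0se^{i\omega(s+k)}ds+[q]\int_{\beta_+}^\infty se^{i\omega(s-\beta_+)}ds\\
&=\Big(\frac i\omega\Big)^2-\frac i\omega\big(\beta+K+k[p]-\beta_+[q]\big).
\end{align*}
By Theorem \ref{formula}, the left side is $\langle L_we_{z'},e_z\rangle$. So \eqref{kernels} gives
\begin{equation}\label{m1}
W=\beta+K+k[p]-\beta_+[q].
\end{equation}
Formula \eqref{W} shows that $\partial_z\partial_{\bar z'}W=0$. Therefore
\begin{equation}\label{m2}
\sum_l[\kappa_l']+k[p']=\beta_+[q'].
\end{equation}
We now solve \eqref{m0}--\eqref{m2}.

(a) Let $\beta\le0$. By \eqref{m2}, each $\kappa_l$ is constant, hence zero. If $k=0$, then $\beta\geq a$ and $w=\beta$. If $k>0$, then $p$ is a constant, nonzero by Lemma \ref{nonzero}. The kernel $[q]=1-|p|^2+|p|^2[E]$ has rank at most one, so $|p|=1$. Thus $w=\beta+k=a$.

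In the other two cases, \eqref{m2} shows that $p$ and all the $\kappa_l$ belong to $V=\operatorname{span}(1,q)$. Let $\Lambda$ denote any finite linear combination of point evaluations which vanishes on $V$.

(b) Applying $\Lambda$ in $z$ and its conjugate in $z'$ to \eqref{m0}, we get $|\Lambda(pE)|^2=0$. Hence $pE\in V$. As $p\not\equiv0$, the functions $p,pE$ form a basis of $V$. Since $1\in V$, the function $1/p$ is an affine function of $E$. All elements of $V$ are then periodic, so $\kappa_l=0$ for every $l$.

By \eqref{m0}, the $\C^2$-valued maps $(1,pE)$ and $(p,q)$ now have the same Gram kernel. They are thus related by a constant unitary matrix; this is the classical lurking isometry argument \cite{AM}. We get
\[
p=\mu_1+\varrho\,pE,\qquad q=\mu_2+\mu_3\,pE,\qquad|\mu_1|^2=|\mu_3|^2=1-|\varrho|^2 .
\]
The function $pE$ is not constant, because $\dim V=2$. So \eqref{m2} reads $k|\varrho|^2=\beta(1-|\varrho|^2)$. We conclude that
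\begin{equation}\label{p}
p=\frac{\mu_1}{1-\varrho E},\qquad|\varrho|^2=\frac\beta a,\qquad|\mu_1|^2=\frac ka .
\end{equation}
On the real line, $|q|=1$ by \eqref{m0}. Hence \eqref{m1} gives
\begin{equation}\label{wave}
w(x)=k|p(x)|^2=\frac{k^2}{a+\beta-2\sqrt{a\beta}\cos(kx+\arg\varrho)} .
\end{equation}

(c) Here $p=0$. If $K=0$, then $[q]=1$ and $w=0$. Otherwise $V\cap L^2_+$ has dimension one, so $K=[\kappa]$ and $V=\operatorname{span}(1,\kappa)$. Applying $\Lambda$ in $z$ to \eqref{m0} shows that $z\kappa\in V$. Thus $\kappa=c/(z-\bar z_0)$ for some $z_0=x_0+iy_0\in\C_+$.

The identity $1-|q|^2=2\Im z\,|\kappa|^2$ then shows that $q$ is a unimodular multiple of $(z-z_0)/(z-\bar z_0)$, and that $|c|^2=2y_0$. From \eqref{m2} we get $|c|^2=4\beta y_0^2$, so $y_0=1/2\beta$. Finally, \eqref{m1} gives $w=|\kappa|^2=R_\beta(\cdot-x_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bore}(i) and of Theorem \ref{fan}]
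We first count the solitons. Suppose that $w$ is a translate of $R_\beta$ with $\beta>a_+$, and let $\kappa$ be the normalized eigenfunction of $L_w$ for $-\beta$. Then
\begin{equation}\label{quasi}
\|(L_{u(t_n)}+\beta)\kappa(\cdot-x_n)\|_{L^2}\to0 .
\end{equation}
Since $L_{u(t_n)}$ is unitarily equivalent to $L_{u_0}$, the number $\beta$ is one of the $\beta_j$.

Fix $\delta>0$ with $\beta_j>a_++2\delta$ for all $j$, and let $t_n\to+\infty$ be any sequence. In the zone $x\ge2(a_++\delta)t_n$, we select successively sequences of points, at mutual distances tending to infinity, along which $u(t_n)$ has a nonzero limit. By Lemma \ref{far} and Proposition \ref{profiles}, these limits are solitons. The corresponding functions in \eqref{quasi} are asymptotically orthonormal. So each $\beta_j$ occurs at most as many times as its multiplicity, and the selection stops. At that point, $u(t_n)$ minus the selected solitons tends to $0$ uniformly in the zone.

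Suppose that some $\beta_j$ occurs fewer times than its multiplicity. Then there are normalized $f_n\in\ker(L_{u_0}+\beta_j)$ such that $g_n=\Omega f_n$ is orthogonal to the functions in \eqref{quasi} with $\beta=\beta_j$. The sequence $g_n$ is bounded in $H^1$. Near a selected soliton $w$, any weak limit of $g_n$ lies in $\ker(L_w+\beta_j)$ and is orthogonal to this kernel. So $g_n\to0$ locally uniformly there.

For $f\in H^1_+\cap\Dom G$, Theorem \ref{formula} gives
\[
(\e x-\beta_j)\Omega f+\frac{\e I_+(f)}{2i\pi}=\Omega(\e G-L_{u_0}-\beta_j)f .
\]
Hence $\limsup_n\|\Omega f\|_{L^2(|\e x-\beta_j|>\delta)}\le\delta^{-1}\|(L_{u_0}+\beta_j)f\|_{L^2}$. By density, this holds for all $f\in H^1_+$. As the eigenspace has finite dimension, the mass of $g_n$ outside the zone tends to $0$. Altogether $\int u(t_n)|g_n|^2\to0$. This contradicts
\[
-\beta_j=\langle Dg_n,g_n\rangle-\int u(t_n)|g_n|^2\ge-\int u(t_n)|g_n|^2 .
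\]

Thus every sequence of times has a subsequence along which the zone contains exactly the solitons $R_{\beta_1},\dots,R_{\beta_N}$. It follows that the infimum over $(x_1,\dots,x_N)\in\R^N$ of
\[
\sum_j\Big|\frac{x_j}{2t}-\beta_j\Big|+\sup_{x\ge2(a_++\delta)t}\Big|u(t,x)-\sum_jR_{\beta_j}(x-x_j)\Big|
\]
tends to $0$ as $t\to+\infty$. We take for $x_j(t)$ approximate minimizers.

The remaining assertions follow by contradiction along a sequence $(t_n,x_n)$ outside the zone, where the sum of the solitons tends to $0$. If $x_n/t_n\to-\infty$, we apply Lemma \ref{far}. Otherwise we apply Proposition \ref{profiles}, and recall that $w=0$ for $a_+<\beta\le a_++\delta$. In the case $\beta=a>0$, both $0$ and the translates of $R_a$ are local uniform limits of translates of $Q_{x_n/2t_n}$.
\end{proof}

\section{Proof of the formula for the phase}\label{s4}

In this section $0<\beta<a$, and we compute the number $\varrho$ in \eqref{wave}. We use the function $Y$ and the constants $c_0,c_1$ of Lemma \ref{Y} in the Appendix.

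\begin{lemma}\label{match}
In the setting of Section \ref{s3}, consider a bounded sequence of solutions of \eqref{Jost} in $X_{\beta^{(n)}}$, with coefficients $\alpha_n,S_n$. Put
\begin{equation}\label{b}
b_n=\sqrt{2\pi}\,e^{-3i\pi/4}\,e^{it_nk_n^2}\,(2t_n)^{i\sigma}\,\frac{c_1}{c_0}\,S_n,
\end{equation}
where $\sigma,c_0,c_1$ are taken at $\beta^{(n)}$. Then $\alpha_n-\varrho\,b_n\to0$.
\end{lemma}

\begin{proof}
We may assume that $\alpha_n$ and $b_n$ converge. We drop the index $n$, so that $\beta=\e x_n$ until we pass to the limit. All norms are taken in $L^2(dx)$.

\emph{The test function.} We choose $\chi$ in \eqref{X} with Fourier support in $(-k/4,k/4)$. Then $m_1\in L^2_+$. We also choose $\theta_1,\theta_2\in C_c^\infty([0,\infty))$ such that
\[
\theta_1+\theta_2=1\ \text{on }[0,2k],\qquad\operatorname{supp}\theta_1\subset[0,2k/3],\qquad\operatorname{supp}\theta_2\subset[k/2,3k].
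\]
These three functions can be taken independent of $n$ for $n$ large. Put
\[
\gamma=\sqrt{2\pi\e}\,e^{-i\pi/4}e^{itk^2},\qquad d=\frac{\gamma S\e^{-\nu}}{c_0},\qquad Z(s)=\frac{Y(s)}s-\frac{c_1}{s+k},\qquad H(s)=\frac{(s-\beta)Y(s)}s .
\]
Then $d=O(\e)$ and $i\e b=dc_1$. We use $Z$ in the upper half-plane and $H$ in the lower one. Both extend analytically across $\R\setminus\{0\}$. We define
\[
f=\alpha\chi\,\cc[\theta_2]+\frac{\gamma m_1}{1-is}+f_3,\qquad f_3=dZ(s+i\e)+b\,\cc[\theta_1].
\]
By Lemma \ref{Y}, $f\in H^1_+$, $xf\in\C+L^2$, and $H(s-i\e)\in\C+L^2_-$. Moreover $\|dZ(s+i\e)\|\lesssim(\e|\log\e|)^{1/2}$. With $\theta=b\theta_1+\alpha\theta_2$, this gives
\begin{equation}\label{f0}
f=\one_{x<0}\,\cc[\theta]+o(1).
\end{equation}
We now apply $\mathcal P=s-\beta+u_0-D$ to the three terms of $f$, up to errors $o(\e)$. We write $\mathcal P_0=u_0-\beta-D$.

\emph{The first two terms.} The function $g=(u_0-a)\chi+i\chi'$ is a Schwartz function, and $\mathcal P_0(\chi e^{ikx})=ge^{ikx}$. For $|s|\le k/4$, stationary phase gives $\cc[\theta_2]=\gamma e^{ikx+i\e x^2/2}+O(\e^\infty)$. By \eqref{chirp},
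\begin{equation}\label{f1}
\mathcal P(\chi\cc[\theta_2])=i\e\chi\cc[\theta_2']+g\,\cc[\theta_2]=i\e\chi\cc[\theta_2']+\gamma\mathcal P_0(\chi e^{ikx})+O(\e^{3/2}).
\end{equation}
Since $|s/(1-is)|\le|\e x|^{3/4}$ and $\gamma=O(\e^{1/2})$, we also have
\begin{equation}\label{f2}
\mathcal P\frac{\gamma m_1}{1-is}=\gamma\mathcal P_0m_1+O(\e^{5/4}).
\end{equation}

\emph{The third term.} The definition of $\nu$ gives $e^{2i\pi\nu}=-\beta/k$, that is,
\begin{equation}\label{power}
(a\one_{x<0}-\beta)(x+i0)^\nu=-\beta(x-i0)^\nu .
\end{equation}
Hence the function $h=\mathcal P_0(x+i)^\nu+\beta(x-i)^\nu$ is $O(\langle x\rangle^{-3/2})$. We claim that
\begin{equation}\label{f3}
\mathcal Pf_3=i\e b\,\cc[\theta_1']+dH(s-i\e)+\gamma Sh+o(\e).
\end{equation}
We check this in three regions. Note that $\gamma Sh$ has norm $O(\e^{3/2})$ on $|s|\ge k/4$, and that $\cc[\theta_1']$ has norm $O(\e^\infty)$ on $s\ge-k/4$.

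On $s\le-k/4$, we may replace $\mathcal P$ by $s+k-D$. Removing the shifts $\pm i\e$ and dropping the derivative of $Z$ produces pointwise errors $O(\e^2\langle s\rangle^{-1})$, whose norm is $O(\e^{3/2})$. Then \eqref{f3} follows from \eqref{chirp}, from $i\e b=dc_1$, and from the identity $(s+k)Z(s+i0)+c_1=H(s-i0)$, which is \eqref{jump}.

On $s\ge-k/4$, the phase of $\cc[\theta_1]$ is not stationary. Integration by parts gives $\cc[\theta_1]=i\e/(s+k)+O(\e^2\langle s\rangle^{-2})$. Therefore
\[
f_3=d\,\frac{Y(s+i\e)}{s+i\e}+O(\e^2\langle s\rangle^{-2})
\]
pointwise, and the $x$-derivative of the remainder obeys the same bound. On $s\ge k/4$, we may replace $\mathcal P$ by $s-\beta-D$, and \eqref{f3} follows as above from the definition of $H$.

On $|s|\le k/4$, write $Y/s=c_0s^\nu+Y_1$ and $H=-\beta c_0s^\nu+H_1$. By Lemma \ref{Y}, the functions $Y_1,H_1$ are $O(|s|^{1/2}|\log|s||)$ near $0$, and their derivatives are $O(|s|^{-1/2}|\log|s||)$. Since $dc_0\e^\nu=\gamma S$,
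\[
\mathcal P\,\frac{d\,Y(s+i\e)}{s+i\e}-dH(s-i\e)-\gamma Sh=d\,\big\{c_0s(s+i\e)^\nu+\mathcal PY_1(s+i\e)-H_1(s-i\e)\big\}.
\]
On the other hand, \eqref{jump} and \eqref{power} give
\[
c_0s(s+i0)^\nu+(s-\beta+a\one_{s<0})Y_1(s+i0)-H_1(s-i0)=0 .
\]
We subtract this identity and use the rapid decay of $u_0-a\one_{x<0}$. The expression in braces is then $O(\e^{1/2}|\log\e|\langle x\rangle^{-1/2})$. After multiplication by $d$, its norm on $|s|\le k/4$ is $O((\e|\log\e|)^{3/2})$. This proves \eqref{f3}.

\emph{Conclusion.} Combining \eqref{f1}, \eqref{f2} and \eqref{f3}, we obtain
\[
\mathcal Pf=i\e\one_{x<0}\,\cc[\theta']+\gamma\big(\mathcal P_0m+\beta S(x-i)^\nu\big)+dH(s-i\e)+o(\e).
\]
The function in parentheses is square integrable, and it lies in $L^2_-$ by \eqref{Jost}. So \eqref{rule} and \eqref{f0} give, for $z\in\C_+$,
\[
(A-x_n-z)f=\Pi\big(\one_{x<0}\,\cc[i\theta'-z\theta]\big)+o(1).
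\]
By \eqref{test}, the scalar product of the left side with $\varphi_{x_n+z}$ does not depend on $z$. We pass to the limit using \eqref{pair}, and find that
\[
p(z)\int_0^k(i\theta'-z\theta)e^{iz\xi}\,d\xi=ip(z)\,(\alpha e^{ikz}-b)
\]
does not depend on $z$. In view of \eqref{p}, this means $\alpha=\varrho b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scat} and of Theorem \ref{bore}(ii)]
Fix $\beta\in(0,a)$ and a solution $m\in X_\beta$ of \eqref{Jost}. We apply Lemma \ref{match} with $x_n=2\beta t_n$. By \eqref{ratio}, $|b_n|^2=2\pi a|S|^2$. Since $|\varrho|^2=\beta/a$, we get
\[
|\alpha|^2=2\pi\beta|S|^2 .
\]
In particular $\alpha=0$ implies $S=0$, and then $m=0$ by Lemma \ref{exist}(a). Lemma \ref{exist}(b) provides a nonzero solution. This proves Proposition \ref{scat}. It also shows that the solution with $\alpha=1$ is bounded in $X_\beta$, locally uniformly in $\beta\in(0,a)$.

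Now let $t_n\to+\infty$ and $x_n/2t_n\to\beta\in(0,a)$. We apply Lemma \ref{match} with $\alpha_n=1$, and get $b_n\to1/\varrho$ along a subsequence. By \eqref{b} and \eqref{ratio}, $\arg b_n=\Theta(t_n,x_n)$ modulo $2\pi$. Formula \eqref{wave} at $x=0$ then gives \eqref{asym} along this subsequence. If instead $x_n/2t_n\to0$, both sides of \eqref{asym} tend to $a$, by Proposition \ref{profiles}(a). As the sequence was arbitrary, the convergence is uniform.
\end{proof}

\section{Final comments and open problems}\label{s5}
We close with three questions which the above results do not settle.

\medskip\noindent
1. Theorem \ref{bore}(i) gives the shape of the solitons at the front of the bore, but not their positions. Formula \eqref{phase} is proved only away from this edge, and $\sigma\to-\infty$ as $k\to0$. The positions $x_j(t)$ are likewise known only up to $o(t)$.

\medskip\noindent
2. Section \ref{s3} uses compactness and gives no rate of convergence. It would be interesting to describe the small radiation in the region $x<0$, as was done for $a=0$ in \cite{GGM}.

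\medskip\noindent
3. The regularity of $u_0$ enters through Theorem \ref{wp} and Section \ref{s2}. The discontinuous datum $a\one_{x<0}$ itself is therefore not covered. We expect \eqref{asym} to hold for it, with the coefficient $S$ read off from the explicit function $m_0$ of the Appendix.

\appendix
\section{Appendix}
Let $0<\beta<a$, and let $k,\sigma,\nu$ be as in \eqref{param}. All estimates below are locally uniform in $\beta$.

\begin{lemma}\label{Y}
There is a holomorphic function $Y$ without zeros on $\C\setminus(-\infty,0]$ such that
\begin{equation}\label{jump}
(s+k)Y(s+i0)=(s-\beta)Y(s-i0),\qquad s<0 .
\end{equation}
Both sides of \eqref{jump} extend analytically and without zeros across $(-\infty,0)$. For some $c_0\ne0$,
\[
Y(s)=c_0s^{\nu+1}\big(1+O(s\log|s|)\big)\quad(s\to0),\qquad Y(s)=1+O\Big(\frac{\log|s|}s\Big)\quad(s\to\infty),
\]
and these expansions can be differentiated. The number $c_1=\lim(s+k)Y(s)/s$, as $s\to-k$ in $\C_+$, satisfies
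\begin{equation}\label{ratio}
\frac{c_1}{c_0}=\sqrt a\,\exp i\Big(\sigma\log k-\frac{5\pi}{12}-\frac1{2\pi}\int_0^{k/\beta}\frac{\log\tau}{1+\tau}\,d\tau\Big).
\end{equation}
\end{lemma}

\begin{proof}
With $\Log$ the principal logarithm, we define $Y$ by $Y(\infty)=1$ and
\[
\frac{Y'}Y=\frac{\nu+1}s+\frac1{2i\pi}\Big(\frac{\Log(s/\beta)}{s-\beta}-\frac{\Log(s/k)+i\pi}{s+k}\Big).
\]
By the choice of $\nu$, the right side is $O(|s|^{-2}\log|s|)$ at infinity. It is regular at $\beta$ and at $-k-i0$, and has a simple pole with residue $-1$ at $-k+i0$. Its jump across the negative axis is $(s-\beta)^{-1}-(s+k)^{-1}$. This gives all the assertions except \eqref{ratio}.

The function $B=(s+k)s^{-\nu-1}Y$ satisfies $B(0)=kc_0$ and $B(-k+i0)=c_1k^{-\nu}e^{-i\pi\nu}$. Integrating $B'/B$ along the upper side of $[-k,0]$, we find
\begin{align*}
\log\frac{B(-k+i0)}{B(0)}&=\frac1{2i\pi}\int_0^k\Big(\frac{\log(\xi/\beta)+i\pi}{\xi+\beta}+\frac{\log(\xi/k)}{k-\xi}\Big)d\xi\\
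&=\frac12\log\frac a\beta+\frac1{2i\pi}\Big(\int_0^{k/\beta}\frac{\log\tau}{1+\tau}\,d\tau-\frac{\pi^2}6\Big).
\end{align*}
Since $k^{1+\nu}e^{i\pi\nu}=-i\sqrt\beta\,k^{i\sigma}$, this is \eqref{ratio}.
\end{proof}

\begin{lemma}\label{exist}
{\rm(a)} A solution $m\in X_\beta$ of \eqref{Jost} with $\alpha=S=0$ is zero.

\noindent{\rm(b)} There is a nonzero solution $m\in X_\beta$ of \eqref{Jost} such that $\|m\|_{X_\beta}\lesssim|\alpha|+|S|$.
\end{lemma}

\begin{proof}
(a) We adapt the identity of Wu \cite{Wu}. We have $m\in H^1_+\cap L^1$, so $\hat m$ is continuous and $\hat m(0)=0$. The function $h=(D+\beta-u_0)m$ lies in $L^2_-\cap L^1$, and $D|m|^2=\bar mh-m\bar h$. Taking the Fourier transform at $\eta>0$ gives
\[
\eta\,\widehat{|m|^2}(\eta)=-\frac1{2\pi}\int_0^\eta\hat m(\xi)\,\overline{\hat h(\xi-\eta)}\,d\xi=o(\eta)\qquad(\eta\to0).
\]
Hence $\|m\|_{L^2}=0$.

(b) We first solve the problem for the sharp step, by the classical reduction to a scalar Riemann--Hilbert problem \cite{Mus}. Given $g$ with $\langle x\rangle^2g\in L^2$, we look for $m\in X_\beta$ such that
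\begin{equation}\label{step}
(D+\beta-a\one_{x<0})m-g\ \text{ has Fourier support in }(-\infty,0].
\end{equation}
All moments of a function $f\in\mathcal S(\R)\cap L^2_+$ vanish, whereas the functionals $\int_{x<0}f$ and $\int_{x<0}xf$ are independent on this space. After subtracting from $m$ a combination of two fixed such functions, we may thus assume that $\hat g(0)=\hat g'(0)=0$.

Let $\Gamma^+$ and $-\Gamma^-$ be the Fourier transforms of $m\one_{x<0}$ and $m\one_{x>0}$. The conditions on $m$ say that these are the upper and lower boundary values of a function $\Gamma$, holomorphic on $\C\setminus[0,\infty)$, with
\begin{equation}\label{RH}
(\xi-k)\Gamma^+-(\xi+\beta)\Gamma^-=\hat g\qquad\text{on }(0,\infty).
\end{equation}
We put
\[
\Gamma(\xi)=\frac{\Psi(\xi)}{(\xi-k)Y(-\xi)} .
\]
By \eqref{jump}, equation \eqref{RH} becomes $\Psi^+-\Psi^-=Y(-\xi-i0)\,\hat g\,\one_{\xi>0}$. The right side belongs to $H^2(\R)$, by Lemma \ref{Y} and Hardy's inequality. We take for $\Psi$ its Cauchy integral. Then $\Psi^\pm\in H^2(\R)$, and $\Psi$ is bounded and Lipschitz in each half-plane. When $g=0$, we can also take $\Psi=1$.

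In both cases, $\Gamma^\pm$ are Fourier transforms of locally square integrable functions supported on the required half-lines. By Lemma \ref{Y}, $\hat m=\Gamma^+-\Gamma^-$ vanishes on $(-\infty,0)$ and has the following form.
\begin{itemize}
\item Near $0^+$, it is a multiple of $\xi^{-\nu-1}e^{-\xi}$ plus a function which vanishes at $0$ and has derivative $O(\xi^{-1/2}|\log\xi|)$.
\item Near $k$, it is a multiple of $(\xi-k+i0)^{-1}$ plus an $H^1$ function.
\item Elsewhere it is locally in $H^1$. Near infinity, $\xi\hat m=\hat g+k\Gamma^++\beta\Gamma^-$ is in $H^1$.
\end{itemize}
The two singular terms are those of the Fourier transforms of $(x+i)^\nu$ and $\chi e^{ikx}$. Since $W^{1,4/3}(\R)\subset H^{3/4}(\R)$, we obtain $m\in X_\beta$.

We have thus constructed a bounded solution operator $\mathcal R:\langle x\rangle^{-2}L^2\to X_\beta$ for \eqref{step}. The choice $\Psi=1$ gives a solution $m_0$ for $g=0$, with $\|m_0\|_{X_\beta}\lesssim1$ and with coefficient $|\alpha|\gtrsim1$.

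Let $v_0=u_0-a\one_{x<0}$. Multiplication by $v_0$ is compact from $X_\beta$ to $\langle x\rangle^{-2}L^2$. By the Fredholm alternative, there is $(c,m)\ne(0,0)$ in $\C\times X_\beta$ such that
\[
m=cm_0+\mathcal R(v_0m).
\]
Then $m\ne0$, and $m$ solves \eqref{Jost}.

Suppose that the estimate in (b) fails for these solutions. Then there is a sequence of them, with parameters converging in $(0,a)$, such that $\|m\|_{X_\beta}=1$ and $\alpha,S\to0$. By (a), every weak limit of $m_1$ is zero. Hence $v_0m\to0$ in $\langle x\rangle^{-2}L^2$, and $\|m-cm_0\|_{X_\beta}\to0$. Comparing the coefficients $\alpha$ gives $c\to0$. So $\|m\|_{X_\beta}\to0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} J. Agler and J. E. McCarthy, \emph{Pick Interpolation and Hilbert Function Spaces}, Amer. Math. Soc., 2002.
\bibitem{BKV} R. Badreddine, R. Killip and M. Vi\c san, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.
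\bibitem{Ben} T. B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. 29 (1967).
\bibitem{BGGM} E. Blackstone, L. Gassot, P. G\'erard and P. D. Miller, \emph{The Benjamin--Ono equation in the zero-dispersion limit for rational initial data: generation of dispersive shock waves}, Comm. Pure Appl. Math. (preprint 2024).
\bibitem{Chen} X. Chen, \emph{Explicit formula for the Benjamin--Ono equation with square integrable and real valued initial data and applications to the zero dispersion limit}, Pure Appl. Anal. 7 (2025); arXiv:2402.12898.
\bibitem{DK} S. Yu. Dobrokhotov and I. M. Krichever, \emph{Multi-phase solutions of the Benjamin--Ono equation and their averaging}, Math. Notes 49 (1991).
\bibitem{EGKT} I. Egorova, Z. Gladka, V. Kotlyarov and G. Teschl, \emph{Long-time asymptotics for the Korteweg--de Vries equation with step-like initial data}, Nonlinearity 26 (2013).
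\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.
\bibitem{Ger} P. G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. 5 (2023).
\bibitem{GerZD} P. G\'erard, \emph{The zero dispersion limit for the Benjamin--Ono equation on the line}, C. R. Math. 362 (2024).
\bibitem{GP} A. V. Gurevich and L. P. Pitaevskii, \emph{Nonstationary structure of a collisionless shock wave}, Sov. Phys. JETP 38 (1974).
\bibitem{ILS} R. Iorio, F. Linares and M. Scialom, \emph{KdV and BO equations with bore-like data}, Differential Integral Equations 11 (1998).
\bibitem{JMS} M. C. Jorge, A. A. Minzoni and N. F. Smyth, \emph{Modulation solutions for the Benjamin--Ono equation}, Phys. D 132 (1999).
\bibitem{Khr} E. Ya. Khruslov, \emph{Asymptotics of the solution of the Cauchy problem for the Korteweg--de Vries equation with initial data of step type}, Math. USSR Sb. 28 (1976).
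\bibitem{Mat} Y. Matsuno, \emph{The small dispersion limit of the Benjamin--Ono equation and the evolution of a step initial condition}, J. Phys. Soc. Japan 67 (1998).
\bibitem{MX} P. D. Miller and Z. Xu, \emph{On the zero-dispersion limit of the Benjamin--Ono Cauchy problem for positive initial data}, Comm. Pure Appl. Math. 64 (2011).
\bibitem{Mus} N. I. Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, 1953.
\bibitem{Ono} H. Ono, \emph{Algebraic solitary waves in stratified fluids}, J. Phys. Soc. Japan 39 (1975).
\bibitem{Sun} R. Sun, \emph{Complete integrability of the Benjamin--Ono equation on the multi-soliton manifolds}, Comm. Math. Phys. 383 (2021).
\bibitem{Wu} Y. Wu, \emph{Simplicity and finiteness of discrete spectrum of the Benjamin--Ono scattering operator}, SIAM J. Math. Anal. 48 (2016).
\end{thebibliography}
\end{document}
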